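# Triangulated surfaces without splitting cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Barnette conjectured in 1982 that every triangulation of a closed surface of genus at least two contains a non-contractible separating cycle. We disprove this conjecture. Every orientable surface of sufficiently large genus has a simplicial triangulation in which every separating cycle bounds a disc. The same holds for non-orientable surfaces of sufficiently large even Euler genus. This also disproves the conjecture of Zha and Zhao on embeddings of face-width three.

## 1. Introduction

A *triangulation* of a closed surface is a simplicial complex homeomorphic to it. Cycles have no repeated vertices. A cycle is *splitting* if it separates the surface into two parts, neither of which is a disc.

**Conjecture (Barnette, 1982; see [MT, Conjecture 5.9.3]).** Every triangulation of a surface of genus at least two has a splitting cycle.

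This conjecture, which is distinct from Barnette's conjecture on Hamiltonian cycles, is a standard motivation for studying irreducible triangulations. It is the first application listed by Boulch, Colin de Verdière and Nakamoto [BCN]. Zha and Zhao [ZZ] conjectured the same conclusion for all embedded graphs of face-width at least three.

The best previous results are as follows.

- Splitting cycles exist when the face-width is at least 6 (orientable case) or at least 5 (non-orientable case) [ZZ].
- Face-width 3 suffices on the Klein bottle [RT], and face-width 4 on the double torus [EZ].
- Barnette's conjecture holds on the double torus [J, S] and on the non-orientable surfaces of Euler genus 2, 3 and 4 [S].
- Mohar and Thomassen [MT, Conjecture 5.9.5] conjectured that the genera of the two sides can be prescribed. Despré and Lazarus [DL] refuted this by computer. Their examples do have splitting cycles.

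**Theorem 1.** There is a constant $g_0$ such that every closed surface, orientable or not, of even Euler genus at least $g_0$ has a triangulation $T$ with the following property. Whenever the triangles of $T$ are partitioned into two subsurfaces meeting along pairwise disjoint cycles, one of the two subsurfaces has only planar components. In particular, $T$ has no splitting cycle.

Triangulations have face-width at least three, so the conjectures of Barnette and of Zha and Zhao are both false. The theorem also proves the conjecture in [DL] that, for every $\alpha>0$, there are triangulations of arbitrarily large genus $g$ in which no splitting cycle has genus greater than $\alpha g$ on both sides. Edge contractions do not create splitting cycles [S, DL], so there are irreducible counterexamples too.

The proof gives no explicit value of $g_0$, and it does not cover odd Euler genus.

**Idea of the proof.** A separating cycle colours the triangles red and blue so that the red triangles around each vertex form an interval. Identifying vertices therefore restricts the possible colourings. We use two kinds of identification.

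Local identifications prevent a red strip from turning around one vertex for a long time and then leaving it (Sections 3 and 4). Global identifications leave a bounded number of *apices*, which every long strip must meet repeatedly (Section 6). Together they bound the length of red strips. Between the two steps we pass to a finite cover that preserves the local identifications and in which short red strips close up only in trivial ways (Section 5). Planar connecting pieces turn the identified complex back into a surface.

## 2. Tools

Vertices of trees and of dual graphs are called *nodes*. The path between two nodes of a tree is written $[x,y]$. The *displacement* of a group acting on a tree is the least distance by which a non-identity element moves a node. We use four known results.

**Theorem A (M. Hall [H]).** Every finitely generated subgroup of a finitely generated free group is an intersection of finite-index subgroups.

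**Theorem B (Wise's malnormal special quotient theorem [W, Theorem 12.2]; see also [AGM]).** Let $H_1,\dots,H_m$ be finitely generated subgroups of a finitely generated free group $F$. Suppose that $H_i\cap fH_jf^{-1}\ne1$ implies $i=j$ and $f\in H_i$. Then there are finite-index subgroups $\dot H_i\le H_i$ such that $F/\langle\!\langle N_1,\dots,N_m\rangle\!\rangle$ is residually finite for all finite-index normal subgroups $N_i\trianglelefteq H_i$ contained in $\dot H_i$.

Wise proves that the quotient is virtually compact special, which implies residual finiteness [HW].

**Theorem C (Greendlinger's lemma for graphical small cancellation).** Let a group $F$ act freely and cocompactly on a locally finite tree $\mathcal T$. Let $(Y_C)$ be an $F$-invariant family of subtrees with finitely many orbits, each cocompact under its stabiliser $H_C$. Suppose that no two members share a path of length greater than $p$. Let $N_C\trianglelefteq H_C$ have finite index and displacement greater than $6p$, with $N_{fC}=fN_Cf^{-1}$. Let $N$ be generated by all the $N_C$.

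Then for every node $x$ and every $f\in N\setminus\{1\}$, the path $[x,fx]$ has a subpath $[a,b]$ in some $Y_C$ such that $\operatorname{dist}(a,hb)\le3p$ for some $h\in N_C\setminus\{1\}$.

To match the usual formulation, label the edges of $\mathcal T/F$ by distinct letters. The graphs $Y_C/N_C$, one for each orbit, then satisfy the $Gr'(1/6)$ condition, with essential pieces of length at most $p$. The label of $[x,fx]$ is a non-empty reduced word representing the identity. It therefore contains all of a relator except for at most three pieces. This follows from the diagram reduction in [O] and [G, §2.3], together with [LS, §V.4].

**Theorem D (Haxell [Ha]).** If the vertices of a finite graph of maximum degree at most $\delta\ge1$ are partitioned into sets of size at least $2\delta$, then some independent set meets all of them.

We use Theorem D to pick objects that are far apart in a graph of bounded degree, one from each of several sufficiently large sets.

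## 3. An infinite model

### 3.1 The complex

Start with a triangle $\tau$ and attach triangles of *level* 1 to two of its sides. For $1\le j<30$, attach triangles of level $j+1$ to both free sides of every triangle of level $j$. This gives a triangulated polygon $\Pi$ with $k=2^{31}+1$ sides. Number its corners anticlockwise modulo $k$. Side $j$ joins corners $j$ and $j+1$, and side 0 is the free side of $\tau$.

Take copies $\Pi_0,\dots,\Pi_{k-1}$ of $\Pi$, and a disc made of $k^2$ triangles around a central vertex. Number the boundary edges of the disc anticlockwise. For $0\le j,c<k$, glue edge $jk+c$ to side $j$ of $\Pi_c$, so as to obtain a closed oriented surface $B$.

Corner $j$ of $\Pi_c$ is identified with corner $j+1$ of $\Pi_{c+1}$ if $c<k-1$, and with corner $j+2$ of $\Pi_0$ if $c=k-1$. After $k$ such steps, $j$ has increased by 1 modulo $k$. So all these corners form a single vertex, called *ordinary*. The other vertex of $B$ is the *apex*.

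Let $\mathcal T$ be the universal covering tree of the dual graph of $B$. Gluing triangles along $\mathcal T$ gives an infinite simplicial complex $U$, whose triangles are the nodes of $\mathcal T$. Its vertices are of two *kinds*, apex and ordinary.

The triangles containing a vertex $v$ form a bi-infinite path $\Phi(v)\subset\mathcal T$, the *fan* of $v$. Fans of adjacent vertices share exactly one edge, and other pairs of fans are disjoint. A *run along $v$* is a path in $\Phi(v)$. A path *touches* $v$ if it has an edge in $\Phi(v)$.

The lifts of one chosen triangle of level 15 in $\Pi_0$ are called *quiet* for each of their three vertices. The lifts of the disc triangle on edge $(k-1)/2$ are *quiet* for their apex. The following properties are immediate from the construction.

**(U1)** Fans of distinct apices are at distance at least 2. Every path with 62 nodes meets an apex fan. Any 100 consecutive neighbours of an ordinary vertex include both kinds.

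**(U2)** Triangles quiet for $v$ occur periodically on $\Phi(v)$. No two quiet triangles are adjacent. A quiet triangle is at distance at least 16 from every apex fan not containing it.

Number the nodes of each fan consecutively by $\mathbb Z$, anticlockwise. For $t\ne v$, the *position* $\operatorname{pos}_v(t)$ is the number of the node of $\Phi(v)$ nearest to $\Phi(t)$. If $t$ and $v$ are adjacent, take the smaller of the two numbers.

An *exit from $v$* is a path $\Delta_0,\Delta_1,\dots,\Delta_\ell$ with only $\Delta_0$ in $\Phi(v)$. Its $j$-th *new vertex* $t_j$ is the vertex of $\Delta_j$ not in $\Delta_{j-1}$. The shortest path from $\Phi(v)$ to $\Phi(t_j)$ is $[\Delta_0,\Delta_j]$, and the exit touches $t_j$ if $j<\ell$. By (U1), at most one of any three consecutive new vertices is an apex.

### 3.2 Targets

Put $R=1100$ and $n_0=5R\,2^R$. Call the two sides of the bipartition of $\mathcal T$ *even* and *odd*. By Theorem A, the deck group of $\mathcal T$ has a finite-index subgroup $F$ that preserves the bipartition and has displacement as large as we wish. This group is free of finite rank. The stabiliser $F_v$ of a vertex is generated by a translation of $\Phi(v)$, of length $P_v$ say. We require $P_v>4R$ for all $v$.

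If the displacement is large enough, Theorem D applied in $\mathcal T/F$ gives an $F$-invariant set of ordered pairs $(v,w)$ of adjacent vertices, called *anchors*, with two properties.

- The edges $\Phi(v)\cap\Phi(w)$ belonging to distinct anchors are more than $2R$ apart. We call them *anchor edges*.
- For every $v$ and every kind occurring among its neighbours, there are exactly $n_0$ orbits under $F_v$ of anchors $(v,w)$ with $w$ of that kind. We number these orbits modulo $n_0$.

Let $v,t$ be distinct non-adjacent vertices, and let $\Delta_0,\dots,\Delta_j$ be the shortest path from $\Phi(v)$ to $\Phi(t)$. We call $t$ a *target* of $v$ if $\Delta_j$ is not an end of an anchor edge and an entry of the following table applies. The table also gives the *sign* of the target.

| $v$ | $t$ | extra condition | sign $+$ | sign $-$ |
|---|---|---|---|---|
| apex | ordinary | none | $1\le j\le6$ | $7\le j\le12$ |
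| ordinary | ordinary | $j$ odd, $\Delta_0$ even | $1\le j\le8$ | $9\le j\le16$ |
| ordinary | ordinary | $j$ odd, $\Delta_0$ odd | $17\le j\le24$ | $25\le j\le32$ |
| ordinary | apex | none | $101\le j\le600$ | $601\le j\le R$ |

**Lemma 2.**

(a) An exit from $v$ touches an ordinary target of $v$ of each sign, provided its length is at least 13 if $v$ is an apex, and at least 33 if $v$ is ordinary.

(b) Let $v$ be ordinary. If the nodes $\Delta_{100},\dots,\Delta_{R+1}$ of an exit from $v$ lie in the fan of one ordinary vertex, then the exit touches two apex targets of $v$ of each sign.

*Proof.* Anchor edges exclude at most two values of $j\le R$, and these values are consecutive.

Among six consecutive new vertices, at most two are apices and at most two are excluded. Among the new vertices for four consecutive odd values of $j$, at most two are apices and at most one is excluded. This proves (a).

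In (b), the new vertices $t_{101},\dots,t_R$ are consecutive neighbours of an ordinary vertex. By (U1), each of the two ranges contains at least five apices. ∎

### 3.3 Blocks

We make the following choices for one vertex $v$ in each $F$-orbit, and transport them by $F$.

List the positions modulo $P_v$ in the order $0,1,-1,2,-2,\dots$. Number the $F_v$-orbits of targets of $v$ by $1,2,\dots$, following this order of positions. The number of its orbit is the *index* of a target. There are fewer than $2^R$ targets at each position, and positions at most $2R$ apart are at most $4R+1$ places apart in the list. Hence

$$\text{targets whose positions differ by at most }2R\text{ have indices differing by less than }n_0. \tag{1}$$

For $i=1,2,\dots$ in turn, take a target $t$ of index $i$ and choose for it a *partner* $w$. We require that $w$ has the same kind as $t$ and that $(v,w)$ is an anchor numbered $i$ modulo $n_0$. We also require that
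$$\mu_i=\operatorname{pos}_v(w)-\operatorname{pos}_v(t)$$
has the sign of $t$, with
$$|\mu_1|\ge1000R,\qquad |\mu_{i+1}|\ge10|\mu_i|.$$
This is possible because anchors recur periodically. Extend the choice $F_v$-equivariantly.

A *block with carrier $v$* consists of a partner $w$ and all the targets of $v$ assigned to it. Its targets have distinct indices, which are congruent modulo $n_0$. Its only member adjacent to $v$ is $w$. Distinct blocks with the same carrier are disjoint.

The *bridge* between two members of a block is the shortest path between their fans. It consists of at most $R$ steps to $\Phi(v)$, a run of length at least $899R$ along $v$, and at most $R$ further steps.

Let $K$ be twice the largest $|\mu_i|$, taken over all carriers. Every bridge is shorter than $K$.

**Lemma 3.**

(a) If $t$ belongs to a block with carrier $v$, then $v$ belongs to no block with carrier $t$.

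(b) Let $t\ne t'$ lie in one block with carrier $v$, and let $s\ne s'$ lie in one block with the same carrier. If $|\operatorname{pos}_v(t)-\operatorname{pos}_v(s)|\le4R$ and $|\operatorname{pos}_v(t')-\operatorname{pos}_v(s')|\le4R$, then the two blocks coincide.

(c) Suppose that $w$ is the partner in one block and also belongs to a second block. Then bridges from $w$ in the two blocks start at different nodes of $\Phi(w)$.

*Proof.* (a) For adjacent vertices, $(v,t)$ and $(t,v)$ cannot both be anchors. For non-adjacent vertices the claim follows from the table, because the ends of a path of odd length have opposite parities.

(b) Put $\mu(u)=\mu_i$ if $u$ is a target of index $i$, and $\mu(u)=0$ if $u$ is a partner. Then
$$|\mu(t)-\mu(t')-\mu(s)+\mu(s')|\le8R.$$
The growth of the $\mu_i$ forces the non-zero terms to cancel in pairs with equal indices. One of $t,t'$ is a target, say $t$. Its term cannot cancel that of $t'$, so $s$ has the same index as $t$. Their positions then differ by a multiple of $P_v>4R$, so $s=t$.

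(c) The first bridge starts at an end of an anchor edge. The second starts either at an end of a different anchor edge or at a node on no anchor edge. ∎

## 4. The geometry of the identifications

A *class* is an equivalence class of vertices of $U$ under the relation generated by lying in a common block. All members of a class have the same kind, and $F$ permutes the classes.

Any two members of a class are joined by a *chain* $t_0,\dots,t_m$ of distinct vertices. Here $t_{i-1}$ and $t_i$ lie in a block with carrier $v_i$, and $v_i\ne v_{i+1}$. Given $x\in\Phi(t_0)$ and $y\in\Phi(t_m)$, consider the walk from $x$ to $y$ that runs along $t_0$, takes the bridge to $t_1$, runs along $t_1$, and so on. Its runs along the $t_i$ are called *connectors*. They may have length zero.

**Lemma 4.** The path $[x,y]$ is obtained from this walk by cancelling at most $R+1$ edges on each side of each interior connector of length zero. Moreover:

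(a) The *carrier run* $[x,y]\cap\Phi(v_i)$ has its ends within $2R$ of $\operatorname{pos}_{v_i}(t_{i-1})$ and $\operatorname{pos}_{v_i}(t_i)$. Its length is at least $800R$ and less than $K$.

(b) The edges of $[x,y]$ in $\Phi(t_i)$ are exactly those of the connector along $t_i$.

(c) If $w$ is none of the $t_i$ and $v_i$, then $[x,y]$ has at most $2R+3$ edges in $\Phi(w)$.

(d) Suppose that a subpath of length $(2r+2)K$ has fewer than $K$ edges in each $\Phi(t_i)$. Then it contains $r$ consecutive carrier runs and extends at least $R$ steps beyond both ends of each.

*Proof.* Backtracking occurs only where two successive bridges start at the same node of $\Phi(t_i)$. After $R$ steps they follow different fans, so they share at most $R+1$ edges. Bridges are much longer than $2R+2$, so the cancellations do not interact.

Between two successive long portions along carriers there are at most $R$ steps, then a connector, then at most $R$ steps. Distinct fans share at most one edge. This proves (c). It also shows that a carrier run differs from the corresponding part of its bridge by at most $R+2$ edges at each end, which proves (a).

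A bridge ending on $\Phi(t_i)$ has no edge in that fan, and a path in a tree cannot return to a fan it has left. Applying this to the subchains on either side of $t_i$ proves (b).

For (d), delete $K/2$ steps from each end of the subpath. Bridges are shorter than $K$, and so are the parts of connectors that occur. The remaining path, of length $(2r+1)K$, therefore contains the uncancelled parts of $r$ consecutive bridges. Now use (a) and $K/2\ge1000R$. ∎

The *hull* of a class $C$ is the smallest subtree containing the fans of its members. Every path in the hull extends to a path $[x,y]$ as in Lemma 4. Let $Y_C$ be the $R$-neighbourhood of the hull, and put
$$p=10K.$$

**Lemma 5.**

(a) Fans of distinct members of a class are at distance at least $800R$.

(b) At most one edge of $U$ joins two given classes.

(c) If $C\ne C'$, then $Y_C\cap Y_{C'}$ contains no path longer than $p$.

*Proof.* Part (a) follows from Lemma 4(a). For the other parts we use the following observation.

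(∗) *Take two paths as in Lemma 4, for distinct classes $C$ and $C'$. Suppose that a carrier run of the first, along $v$, is also the intersection of the second with $\Phi(v)$. Then $v$ is a member of the chain in $C'$.*

Indeed, by Lemma 4(c), $v$ is a member or a carrier of the second chain. If it were a carrier, Lemmas 4(a) and 3(b) would give a block common to $C$ and $C'$.

(b) Let $ts$ and $t's'$ be distinct edges with $t,t'\in C$ and $s,s'\in C'$. By (a), $C\ne C'$. Choose triangles $x$ and $y$ containing these two edges. The path $[x,y]$ is described both by a chain $t=t_0,\dots,t_m=t'$ and by a chain $s=s_0,\dots,s_l=s'$. We may assume $m\ge1$. By (∗), the first carrier $v_1$ of the first chain is some $s_j$.

If $l=0$, then $[x,y]\subset\Phi(v_1)$, so $m=1$. Then $t$ and $t'$ are two neighbours of $v_1$ in one block with carrier $v_1$, which is impossible.

If $l\ge1$, then $s_j$ lies in a block of the second chain, with carrier $w$ say. By (∗) with the roles exchanged, $w\in C$. By Lemma 4(b), one end of the run of $[x,y]$ along $s_j=v_1$ is within $R$ of $\Phi(w)$. By Lemma 4(a), this end is within $3R$ of $\Phi(t_0)$ or $\Phi(t_1)$. Part (a) gives $w\in\{t_0,t_1\}$. So each of $w$ and $v_1$ lies in a block carried by the other, contrary to Lemma 3(a).

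(c) Otherwise the two hulls share a path of length $6K$. This path has no run of length $K$, since by Lemma 4 such a run would be along a vertex of both classes. By Lemma 4(d), its interior contains two consecutive carrier runs of a chain in $C$. By (∗), both carriers lie in $C'$. Each is adjacent to a member of $C$, namely the partner in its block. This contradicts (b). ∎

Let $H_C$ be the stabiliser of $C$ in $F$. Every node of $Y_C$ is within $K+R$ of the fan of a member of $C$, so each node lies in only finitely many of the $Y_C$. Consequently there are finitely many orbits of classes, and $H_C$ acts cocompactly on $Y_C$. In particular $H_C$ is finitely generated.

A non-identity element of $H_C\cap H_{C'}$ has its axis in $Y_C\cap Y_{C'}$. Thus $H_C\cap H_{C'}=1$ whenever $C\ne C'$. So Theorem B applies to the stabilisers of orbit representatives of all classes, and also to those of the ordinary classes alone.

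## 5. A finite surface

### 5.1 Making the classes finite

By Theorem A, choose a finite-index normal subgroup $F_1$ of $F$ with the following properties, and put $N_C=H_C\cap F_1$.

1. The groups $N_C$ lie in the subgroups supplied by both applications of Theorem B.
2. An apex target and its partner are never in the same $F_1$-orbit.
3. The displacement of $F_1$ exceeds $10p$, and is large enough for the use of Theorem D at the start of §5.2.

For property 2, note that there are finitely many $F$-orbits of target–partner pairs. If the partner of $t$ is $ft$, it suffices to separate $f$ from the cyclic group $F_t$.

Let $N^*$ be generated by all the $N_C$, and let $N$ be generated by those with $C$ ordinary. Both $F/N^*$ and $F/N$ are residually finite. Let $d$ be the largest diameter of the finite graphs $Y_C/N_C$.

A path is *$C$-taut* if it lies in $Y_C$ and projects to a shortest path in $Y_C/N_C$. A path is *thin* if it has at most $p$ edges in $Y_C$ for every ordinary class $C$.

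**Lemma 6.** Suppose that $[x,fx]$ is a concatenation of paths, all longer than $p$ except possibly the first and the last. Suppose that one of the following holds.

- $f\in N^*$, and each part is assigned a class $C$ for which it is $C$-taut.
- $f\in N$, and each part is either thin or is assigned an ordinary class $C$ for which it is $C$-taut.

If consecutive parts are never assigned the same class, then $f=1$.

*Proof.* Otherwise take $[a,b]\subset Y_C$ and $h$ from Theorem C. The length of $[a,b]$ exceeds $7p$. A part not assigned $C$ has at most $p$ edges in $[a,b]$, by thinness or by Lemma 5(c). Hence, after deleting at most $p$ edges from each end of $[a,b]$, we obtain a subpath $[a',b']$ of a single $C$-taut part. Its length exceeds $5p$, while $\operatorname{dist}(a',hb')\le5p$. This contradicts tautness. ∎

By residual finiteness, choose a finite-index normal subgroup $F_2$ of $F$ with $N^*\le F_2\le F_1$, such that every element of $F_2$ moving some node of $\mathcal T/N^*$ by at most $2d$ lies in $N^*$.

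**Lemma 7.** Let $f\in F_2$.

(a) If $Y_C\cap fY_C\ne\emptyset$, then $f\in N_C$.

(b) If an edge $e$ joins $C$ to $C'$ and an edge $e'$ joins $C$ to $fC'$, then $e'\in N_Ce$.

*Proof.* (a) There is a node $x$ with $x,fx\in Y_C$, so $f\in N^*$. Choose $h\in N_C$ such that $[x,hfx]$ is $C$-taut. Lemma 6 gives $hf=1$.

(b) Choose triangles $x\supset e$ and $x'\supset e'$. Then $x,x'\in Y_C$ and $x',fx\in Y_{fC'}$, so $f\in N^*$. After multiplying $e'$, $x'$ and $f$ by an element of $N_C$, we may assume that $[x,x']$ is $C$-taut. After multiplying $f$ on the left by an element of $N_{fC'}$, we may also assume that $[x',fx]$ is $fC'$-taut.

The classes $C$ and $fC'$ differ, by Lemma 5(a). The path $[x,fx]$ is a subpath of $[x,x']$ followed by a subpath of $[x',fx]$. Lemma 6 gives $f=1$, and Lemma 5(b) gives $e=e'$. ∎

The *type* of an apex is the $F_2$-orbit of its class. Let $M$ be the number of types. Lemmas 7(a) and 5(a) show that

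$$\text{distinct apices whose fans are at distance at most }2R\text{ have different types.} \tag{2}$$

In particular $M\ge4$. Put $D=50K^2M$.

### 5.2 Sites and the last cover

For every ordinary vertex of $U/F_2$, choose a triangle quiet for it. We call this triangle a *site* and the vertex its *owner*. The fans in $U/F_2$ are long, so by Theorem D we can choose the sites at mutual distance at least $5p$. Their lifts to $U$, with the lifted owners, are the *ordinary sites*. These are also at mutual distance at least $5p$.

Let $\rho\ge D+2Dd$ be large. Since $F/N$ is residually finite, there is a finite-index normal subgroup $F_3$ of $F$ with $N\le F_3\le F_2$ such that

$$\text{every element of }F_3\text{ moving some node of }\mathcal T\text{ by at most }\rho\text{ lies in }N. \tag{3}$$

Let $S=U/F_3$. This is a connected closed oriented surface made of finitely many triangles. Classes, types and ordinary sites descend to $S$, and fans become cycles of its dual graph.

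For ordinary $C$ we have $H_C\cap F_2=N_C\le F_3$. So every ordinary vertex of $S$ owns exactly one site. Moreover, Lemmas 7 and 5(a) give the following property.

**(S)** No edge of $S$ has both ends in one class. Each ordinary class is joined by at most one edge to any other class, and by at most one edge to the set of all apices of any given type.

Let $\Gamma$ be the dual graph of $S$ after identifying, for each ordinary class, all the sites owned by its members. The degrees of $\Gamma$ are bounded independently of $\rho$.

Paths in apex fans are thin, by Lemma 5(c). By Lemma 6 and (3), every apex fan of $S$ is therefore longer than $\rho$. For $\rho$ large enough, Theorem D lets us choose the following *far sites*, at mutual distance greater than $D$ in $\Gamma$:

- for each apex of $S$, one triangle quiet for it and owned by it;
- two *spare* sites without owners, which are quiet triangles of level 15 other than the ordinary sites.

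Every vertex of $S$ now owns exactly one site. No two sites are adjacent, and an apex fan contains only its own site.

## 6. The triangulation

Number the types $1,\dots,M$ and the apices of $S$ as $a_1,\dots,a_A$. Put $q=2A$. Take $n$ disjoint copies of $S$. Give each copy a parameter
$$(\sigma,\xi)\in\operatorname{Sym}(M)\times\mathbb Z_q^M,$$
in such a way that every parameter occurs. Any $n\ge M!\,q^M$ is allowed.

In a copy with parameter $(\sigma,\xi)$, an apex $a_j$ of type $c$ receives the *label* $i=\sigma(c)$ and the *height* $\xi_i+2j\in\mathbb Z_q$.

Partition the vertices of all the copies into cyclically ordered *bundles*.

- Each ordinary class in each copy is a bundle, in any cyclic order.
- For each label $i$, the apices with label $i$ in all the copies form one bundle. They are ordered by height, with apices of equal height consecutive.

Remove a small open disc from the interior of every site. For a bundle with $m$ members, attach a sphere with $m$ holes to the sites that they own. In each copy, close the two spare holes either with an annulus or with two discs. All the attached pieces are called *hubs*, and all of them are planar. The result is a connected closed surface $\Sigma$.

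For each bundle, draw a star whose centre lies in its hub. Its legs leave the centre in the chosen cyclic order, and run through the hub and the sites to the members of the bundle. These stars are disjoint trees. Contract each of them to a point, which does not change the homeomorphism type of the surface. By (S), the edges of the copies now form a simple graph whose vertices are the bundles.

The triangles that are not sites remain faces of this graph. We call them *old triangles*. Every other face comes from one hub and is a disc or an annulus. Triangulate each such face as follows.

1. Put a triangle with its own new vertex on every boundary edge.
2. Fill each corner with one triangle, by joining the two neighbouring new vertices.
3. Triangulate the remaining disc or annulus simplicially, using only new vertices.

This gives a simplicial triangulation $T$. By construction it has the following property.

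**(T)** Around the vertex of $T$ given by a bundle, the old triangles appear fan by fan in the cyclic order of the bundle. Each fan is cut open at the site owned by its vertex.

**The surfaces obtained.** Attaching all hubs compatibly with the orientations makes $\Sigma$ orientable. Some apex hub meets one copy in at least two sites, by property 2 of $F_1$. Reversing one of these attachments makes $\Sigma$ non-orientable and preserves (T).

A hub with $m$ holes changes the Euler characteristic by $2-2m$. If $j$ of the copies receive a spare annulus, then
$$\chi(\Sigma)=2M-cn-2j,$$
where $c$ is a positive even integer independent of $n$ and $j$. We may choose any large $n$ and any $j$ with $0\le j\le n$. Thus we obtain every closed surface of sufficiently large even Euler genus.

## 7. One side is planar

Take a partition as in Theorem 1 and colour its two subsurfaces red and blue. Around every vertex of $T$, the red triangles form a cyclic interval, possibly empty or the whole circle. This is the only property of the colouring that we use.

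### 7.1 Choosing the side

Call a label *red-wide* if, for some height, all old triangles at all apices with this label and height are red. Define *blue-wide* in the same way. Each label occurs with all $q\ge3$ heights. By (T), each label is therefore red-wide, blue-wide, or both.

**Lemma 8.** After exchanging the colours if necessary, there is an *exceptional* label such that, for every other label, each copy of $S$ has at most one apex with that label lying in a red old triangle.

*Proof.* Suppose that at least two labels are red-wide and at least two are blue-wide. Since $M\ge4$, there are distinct labels $i_1,\dots,i_4$ with $i_1,i_3$ red-wide and $i_2,i_4$ blue-wide.

Take an ordinary vertex of $S$ and four of its apex neighbours, in cyclic order. They have distinct types by (S). In some copy they receive the labels $i_1,\dots,i_4$ and the four heights that witness wideness. Each of the four edges lies in an old triangle. So red, blue, red, blue occur in this cyclic order around a vertex of $T$, which is impossible.

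We may therefore assume that at most one label is red-wide. Take it as the exceptional label, or take any label if there is none.

Two apices with the same label in the same copy have heights that are neither equal nor consecutive in $\mathbb Z_q$. If both lie in red old triangles, the red interval at their bundle contains a whole height between them. Their label is then red-wide. ∎

### 7.2 Local restrictions

Fix one copy of $S$. Call a triangle *pink* if it is a site or a red old triangle. Pull these notions back to $U$, and call a path pink if all its nodes are pink. Since sites are non-adjacent, every edge of a pink path has a red old triangle at one of its ends.

**Lemma 9.** No pink path of length at most $p$ touches two distinct members of an ordinary class.

*Proof.* Suppose that such a path touches $t$ and $t'$. It contains the shortest path $[\Delta,\Delta']$ from $\Phi(t)$ to $\Phi(t')$.

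*Step 1. After possibly exchanging $t$ and $t'$, a pink run of length $K$ along $t$ starts at $\Delta$.*

Ordinary sites are at least $5p$ apart. So we may assume that $t$ owns no site within $2K$ of $\Delta$. Let $J$ be the part of $\Phi(t)$ within $2K$ of $\Delta$. By (T), the old triangles of $J$ are consecutive among the old triangles around the corresponding vertex $u$ of $T$.

There is a red old triangle in $\Phi(t)$ within distance 1 of $\Delta$, and another in $\Phi(t')$ within distance 1 of $\Delta'$. Both give triangles at $u$. The second is not in the image of $J$, because the two fans are disjoint and the displacement of $F_3$ exceeds $10p$.

The red interval at $u$ contains both triangles. It therefore contains all old triangles of $J$ on one side of the first. This gives the required run. Let $\varepsilon\in\{+,-\}$ be its direction. The run touches the partner of every target of $t$ that has sign $\varepsilon$ and is positioned at $\Delta$.

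*Step 2. The vertices $t,t'$ do not lie in a common block with an ordinary carrier.*

Otherwise $[\Delta,\Delta']$ is their bridge. It is an exit from $t$ that reaches the fan of the carrier within 32 steps. By Lemma 2(b), it touches two apex targets of $t$ of sign $\varepsilon$. They have different types, by (2). The run from Step 1 touches both of their partners.

Each of these targets has the same type as its partner, and the two are distinct in $S$ by property 2 of $F_1$. Thus two different labels each occur on two apices of our copy that lie in red old triangles. This contradicts Lemma 8.

*Step 3. The general case.*

By Lemmas 5(a) and 2(a), the first 33 steps of $[\Delta,\Delta']$ touch an ordinary target of $t$ of sign $\varepsilon$. The run from Step 1 touches its partner. Together they form a pink path of length at most $p$ that touches two ordinary members of a block with ordinary carrier $t$. Step 2, applied to this path, gives a contradiction. ∎

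**Lemma 10.** Suppose that a pink path consists of a run along $v$ ending at $\Delta$, followed by an exit from $v$. Suppose that the exit has length at least 13 if $v$ is an apex, and at least 33 otherwise. Then the run has length at most $|\mu_i|$, where $i$ is the index of some target of $v$ positioned at $\Delta$. In particular, the run is shorter than $K$.

*Proof.* By Lemma 2(a), the exit touches an ordinary target whose sign points from $\Delta$ back along the run. Let $i$ be its index. A run longer than $|\mu_i|$ would touch its partner, contrary to Lemma 9. ∎

**Lemma 11.** A pink path with no run of length $K$ along an ordinary vertex is thin.

*Proof.* Otherwise it has a subpath $\pi$ of length $8K$ in the hull of an ordinary class $C$. By Lemma 4(d), $\pi$ contains three consecutive carrier runs and extends at least $R$ steps beyond each.

Suppose that one of the three bridges joins two targets, of indices $i<j$. Then $j\ge i+n_0$, and the carrier run has length at least $0.9|\mu_j|-4R$. One of its ends is within $2R$ of the position of the target of index $i$. By (1), every target positioned at that end has index less than $j$. Lemma 10 bounds the length of the run by $|\mu_j|/10$, a contradiction.

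Hence each of the three bridges has a partner at one end. The connector along that partner has positive length. In the interior of the chain this follows from Lemma 3(c), and at an end of the chain it holds because $\pi$ continues past the carrier run. So $\pi$ touches that partner.

The first and third bridges give two distinct members of $C$ touched by $\pi$, contrary to Lemma 9. ∎

### 7.3 Pink paths and cycles in one copy

The identified sites of $\Gamma$ count as pink nodes. A path or cycle of $\Gamma$ makes a *jump* when it enters such a node through one site and leaves through a different site.

Cutting at the jumps divides it into *segments*. These are non-backtracking walks in the dual graph of $S$, so they lift to paths in $\mathcal T$. A cycle without jumps lifts to a periodic bi-infinite path.

**Lemma 12.** No pink path in $\Gamma$ joins two distinct far sites. Every pink cycle in $\Gamma$, other than an apex fan, has length at most $D$.

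*Proof.* Let $P$ be a pink path joining distinct far sites, or a pink cycle that is not an apex fan. It suffices to show that $P$ has length at most $D$. Note that $P$ is not contained in an apex fan, since such a fan contains only one site.

Let $z$ be an apex of $S$. By (T), the red old triangles of its fan form at most two arcs, so the pink nodes form at most three. If $P$ meets a maximal pink arc, then $P$ leaves the fan at some node of that arc. By (U2), it then takes at least 16 steps before it can reach a site. By Lemma 10, the arc extends fewer than $K$ steps in each direction from that node. So the arc has fewer than $2K$ nodes, and $P$ has fewer than $6K$ nodes in the fan of $z$.

Call a node *marked* if it is a red old triangle at an apex with a non-exceptional label. By Lemma 8, $P$ has at most $6KM$ marked nodes.

Consider a subpath of length $3K$ in a lifted segment. It has fewer than $2K$ nodes in each apex fan. By (U1), its interior therefore touches two distinct apices whose fans are at distance at most 62. Their labels differ, by (2). Hence the interior contains a marked node.

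A segment of length $\ell\ge3K$ thus has at least $\lfloor\ell/3K\rfloor\ge\ell/6K$ marked nodes. Segments with jumps at both ends have length at least $5p$, and there are at most two other segments. So $P$ has length at most $36K^2M+6K\le D$. ∎

**Lemma 13.** Every pink cycle $P$ in $\Gamma$ is the fan of a vertex of $S$.

*Proof.* By Lemma 12 we may assume that $P$ has length at most $D$.

Suppose first that $P$ has no jump. If its periodic lift has a run of length $K$ along an ordinary vertex, then by Lemma 10 it never leaves that fan, and we are done. Otherwise the lift is thin, by Lemma 11. One period is a path $[x,fx]$ with $1\ne f\in F_3$. By (3), $f\in N$, contrary to Lemma 6.

Now suppose that $P$ has a jump. Lift $P$ to a periodic sequence of *legs*, each of which is a path in $\mathcal T$ between ordinary sites.

- A jump lifts to a path between two sites whose owners lie in one class $C$. This path lies in $Y_C$, and we assign it $C$.
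- Suppose that a lifted segment has a run of length $K$ along an ordinary vertex $t$. By Lemma 10, it lies within distance 33 of $\Phi(t)$. We assign it the class $C$ of $t$. It lies in $Y_C$.
- Every other lifted segment is thin, by Lemma 11, and is assigned no class.

The legs cannot all be assigned the same class $C$. If they were, $P$ would have just one jump, since it visits the node of $C$ only once. Its single segment would lift to a path near one fan $\Phi(t)$ with $t\in C$, and both end sites would be owned by members of $C$. By Lemma 5(a), both owners would be $t$. The two sites would then coincide in $S$, contrary to the definition of a jump.

Merge consecutive legs that are assigned the same class. At least two legs remain in each period. Otherwise the classes of successive legs would be $F_3$-translates of one another, and hence equal by Lemma 7(a). Since $P$ is a cycle, the two ends of each remaining leg are distinct sites of $S$.

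Take one period. In turn, replace each leg assigned a class $C$ by a $C$-taut path. This moves its final node by an element of $N_C$, and we translate the later legs by that element. Consecutive legs are still never assigned the same class, and no two unassigned legs are consecutive.

We obtain a walk from a node $x$ to $fx$, with $f\in F_3$ and length at most $D+2Dd$. By (3), $f\in N$.

Each leg joins distinct ordinary sites and so has length at least $5p$. Consecutive legs cancel in at most $p$ edges, by thinness or by Lemma 5(c). After these cancellations we have a path $[x,fx]$ of positive length that satisfies the hypotheses of Lemma 6. This is a contradiction. ∎

### 7.4 Proof of Theorem 1

We use homology with coefficients in $\mathbb Z_2$. Let $H\subset\Sigma$ be the union of the hubs, and let $Z$ be obtained from $\Sigma$ by collapsing each hub to a point. Thus $Z$ consists of the copies of $S$, with the centres of the sites on each hub identified. The dual graphs of the copies form a graph $G\subset Z$. It is obtained from the copies of $\Gamma$ by identifying the far sites on each hub.

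Consider a pink cycle of $G$. If it passed from one far site to another through such an identification, it would contain a pink path between two distinct far sites in one copy of $\Gamma$. Lemma 12 excludes this. So it is a cycle in one copy of $\Gamma$, and by Lemma 13 it is a fan. A fan bounds a disc around its vertex. Hence every pink closed walk of $G$ is null-homologous in $Z$.

The first homology of the red subsurface of $T$ is generated by closed curves that avoid the vertices and pass from triangle to triangle across edges. Such a curve $\gamma$ avoids the contracted stars, so it is also a curve in $\Sigma$. Each passage of $\gamma$ through new triangles maps into the sites of one hub, joined at their centres. Its image in $Z$ is therefore homotopic to a pink closed walk of $G$, and is null-homologous.

Since $H_1(\Sigma,H)$ is the homology of $Z$ relative to the collapsed hubs, the class of $\gamma$ vanishes in $H_1(\Sigma,H)$. It therefore comes from $H_1(H)$. The hubs are disjoint planar surfaces, so any two classes coming from $H_1(H)$ have intersection number zero.

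Thus the mod 2 intersection form of the red subsurface vanishes. The red subsurface contains neither a handle nor a Möbius band, so all its components are planar.

If the two subsurfaces are the sides of a single separating cycle, the red side is a connected planar surface with one boundary component, that is, a disc. So $T$ has no splitting cycle. By Section 6, such a $T$ exists on every closed surface of sufficiently large even Euler genus. ∎
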